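\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\h{\mathcal H}
\def\p{\mathcal P}
\def\q{\mathcal Q}
\def\o{\mathcal O}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\a{\alpha}
\def\e{\varepsilon}
\def\la{\lambda}
\def\Si{\Sigma}
\def\Ci{C^\infty}
\def\Id{\mathrm{Id}}
\def\vol{\mathrm{vol}}
\def\End{\mathrm{End}}

\begin{document}

\title[Normal forms and exponentially mixing Anosov actions]
{Non-stationary normal forms and global rigidity of exponentially mixing Anosov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

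\begin{abstract}
We prove the Katok--Spatzier global rigidity conjecture for exponentially mixing $\Z^k$ actions. If a smooth volume preserving $\Z^k$ action on a closed manifold has one Anosov element, and some subgroup $\Z^2$ mixes exponentially, then the action is smoothly conjugate to an affine action on an infranilmanifold. Nothing is assumed about the manifold, the Lyapunov spectrum, or uniform hyperbolicity of the other elements. A version for equilibrium states characterizes the affine Anosov actions without rank one factors. For actions of $\Z^q\times\R^p$ we obtain local homogeneity. These results follow from a regularity theorem, proved using normal forms: every measurable invariant section of every smooth linear extension of such an action is $\Ci$.
\end{abstract}

\maketitle

\section{Introduction}

Non-stationary normal forms were developed by Guysinsky and Katok \cite{GK} as a tool for rigidity, and Katok and Spatzier \cite{KtSp97} used them to prove local rigidity of algebraic Anosov actions of higher rank abelian groups. The narrow spectrum theory, including the resonance form and the centralizer, is presented by Kalinin in \cite{K}. It gives continuous charts, but its spectral assumption is usually known only near an algebraic system. For a general action one has the measurable theory of Kalinin and Sadovskaya \cite{KS17} and Melnick \cite{M}, which gives charts on almost every leaf and no uniform bounds.

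\vskip.2cm

The corresponding global problem is the conjecture of Katok and Spatzier that a higher rank abelian Anosov action without rank one factors is smoothly conjugate to an algebraic one. For $\Z^k$ actions on infranilmanifolds it was proved by Rodriguez Hertz and Wang \cite{RHW}, following Fisher, Kalinin, and Spatzier \cite{FKS}. In that case a topological conjugacy to an algebraic model is known in advance, and the absence of rank one factors is used through exponential mixing of the model.

On an arbitrary manifold there is no model to start from. The classification results of \cite{KSp,KS06,DX,SV,DSVX} assume a dense set of Anosov elements, together with a condition on the coarse Lyapunov distributions such as dimension one, conformality, joint integrability, or absence of resonances. Without many Anosov elements, there are results for actions of maximal rank \cite{KKRH,KtR}; see also \cite{Ar} for codimension one actions. Vinhage \cite{V} showed that for $\R^k$ actions with one Anosov element the conjecture is false as stated, since a time change can hide a rank one factor.

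\vskip.2cm

Our goal is to prove global rigidity on an arbitrary manifold, with one Anosov element and arbitrary Lyapunov spectrum, when the higher rank assumption is expressed as exponential mixing of a subgroup $\Z^2$. For affine $\Z^k$ actions this is equivalent to the absence of rank one factors. Hence we obtain a characterization: a $\Z^k$ action is smoothly conjugate to an affine Anosov action without rank one factors if and only if some subgroup $\Z^2$ contains a transitive Anosov diffeomorphism and mixes its measure of maximal entropy exponentially. We do not prove that the absence of rank one factors implies exponential mixing for non-algebraic actions. By our result, this implication is exactly what remains of the conjecture for $\Z^k$ actions with a transitive Anosov element.

\vskip.2cm

As in \cite{KS06,DX}, we construct a smooth invariant connection and apply a theorem of Benoist and Labourie \cite{BL}. The difficulty is that all Lyapunov objects are a priori only measurable. We make them smooth in two steps.

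First we show that they are smooth along almost every stable and unstable leaf. The classical argument \cite{KtSp96,KtSp97} uses recurrence of elements which act isometrically on a coarse Lyapunov foliation. Here these elements may have unbounded growth, and we replace recurrence by entropy: a subexponential distortion can be recorded at zero entropy cost (Lemma \ref{record}). This lemma is related to the invariance principle \cite{L,AV}, to the $\pi$-partition trick \cite{KtSp96}, and to the fine tail fields studied in \cite{PT}. The passage from mixing to equidistribution of leaves is by thickening, as in \cite{DKRH}. Treating normal forms through spaces of polynomial functions follows \cite{BEFRH}, and the transport we use along the leaves is a nonlinear version of the measurable connections of \cite{EM}.

Then we show that an invariant section which is smooth along almost every stable and unstable leaf is smooth on the manifold (Proposition \ref{uniform}). Unlike the Liv\v sic regularity theorems for linear cocycles, see e.g. \cite{NT}, this step needs no bunching and no initial continuity.

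\section{Preliminaries and notations}

\subsection{Anosov actions and mixing}
We view $A=\Z^q\times\R^p$ as a subgroup of $\R^k$, where $k=p+q\ge2$. Let $\a$ be a locally free $\Ci$ action of $A$ on a closed connected manifold $M$ of dimension $d$. We often write $ax$ for $\a(a)x$, and we denote by $\o$ the foliation into orbits of $\R^p$. An element $a_0$ is {\em Anosov} if $f=\a(a_0)$ preserves a continuous splitting $TM=E^s\oplus T\o\oplus E^u$, uniformly contracts $E^s$, and uniformly expands $E^u$. For $p=0$ this means that $f$ is an Anosov diffeomorphism. The corresponding foliations are denoted by $W^s$ and $W^u$.

A discrete subgroup $B\subset A$ is {\em exponentially mixing} for an invariant probability measure $\mu$ if there are $C,l,\vartheta>0$ such that for all $b\in B$ and $\phi,\psi\in\Ci(M)$
\begin{equation}\label{mix}
\Big|\int\phi\cdot(\psi\circ\a(b))\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-\vartheta\|b\|}\,\|\phi\|_{C^l}\|\psi\|_{C^l}.
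\end{equation}
By smoothing, the same estimate with another $\vartheta$ holds for H\"older norms.

\subsection{Linear extensions and Lyapunov foliations}\label{Lyap}
A {\em linear extension} is a $\Ci$ vector bundle $\E$ over $M$ with a $\Ci$ action of $A$ by bundle automorphisms covering $\a$. For an ergodic measure $\mu$, the Oseledets theorem for commuting maps \cite{BRHW} gives a measurable invariant splitting $\E=\bigoplus\E^\omega$. Here the $\omega$ are linear functionals on $\R^k$, and $\a(a)$ has the single exponent $\omega(a)$ on $\E^\omega$. The projections to $\E^\omega$ are measurable invariant sections of $\End(\E)$. Functionals add under tensor products, a measurable invariant sub-bundle is the sum of its intersections with the $\E^\omega$, and a measurable invariant section lies in $\E^0$.

For an Anosov action we have $TM=T\o\oplus\bigoplus_{\la\in\Delta}E^\la$, where $\Delta$ is a finite set of nonzero functionals. For $\Si\subset\Delta$ let $C(\Si)$ be the convex cone generated by $\Si$. We call $\Si$ {\em closed} if $\Delta\cap C(\Si)=\Si$ and all functionals in $\Si$ are negative on some $a$. The sets
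$$
\Si_a=\{\la\in\Delta:\ \la(a)<0\},\qquad a\in\R^k,
$$
are closed, and so are the {\em coarse Lyapunov classes} $\chi$, the intersections of $\Delta$ with rays. The sign of $\chi(a)$ is well defined. For a closed set $\Si$, intersections of Pesin stable manifolds give the Lyapunov foliation $W^\Si$ tangent to $\bigoplus_{\la\in\Si}E^\la$, see \cite[Section 4]{BRHW}. In particular, $W^s=W^{\Si_{a_0}}$.

If all functionals in $\Si$ are positive on $a$, then $T=\a(a)$ has an {\em increasing partition} $\xi$ subordinate to $W^\Si$ \cite{LY,BRHW}. Its atom $\xi(x)$ is a relatively compact neighborhood of $x$ in the leaf, the partitions $T^{-n}\xi$ increase to the partition into points, and the sets $(T^n\xi)(x)$ exhaust the leaf.

We fix a countable dense subgroup of $A$ containing all elements that we use. A point is {\em typical} if it belongs to a set of full measure invariant under this subgroup. This set will be decreased as needed.

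\subsection{Resonance and strict sub-resonance maps}\label{poly}
Fix a closed set $\Si$ and a linear extension $\E$. Let $V=V^\Si=\bigoplus_{\la\in\Si}V^\la$ and $F=\bigoplus F^\omega$ be vector spaces with $\dim V^\la=\dim E^\la$ and $\dim F^\omega=\dim\E^\omega$. We give their coordinates $v_i$ and $w_j$ the corresponding {\em weights} $\la_i$ and $\omega_j$. The weight of a monomial is the sum of the weights of its factors. The vector fields $v^s\partial_{v_i}$ and $v^sw_j\partial_{w_i}$ have weights $\la_i-\sum s_n\la_n$ and $\omega_i-\omega_j-\sum s_n\la_n$.

The {\em resonance group} $R$ consists of the polynomial automorphisms of the vector bundle $V\times F\to V$ which preserve the weights of polynomials. It contains the central elements $z_a$, $a\in\R^k$, which multiply a coordinate of weight $\nu$ by $e^{\nu(a)}$. The above vector fields with weights in $C(\Si)\setminus\{0\}$ span a finite dimensional nilpotent Lie algebra. The corresponding {\em strict sub-resonance group} $S$ contains the translations of $V$, is normalized by $R$, and meets $R$ trivially.

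Choose $a$ on which $\Si$ is negative, and define the {\em degree} of a monomial of weight $\nu$ as $-\nu(a)$. Let $\p$ be the span of the monomials $v^s$ and $v^sw_j$ of degree at most $D$, where $D$ is so large that $\p$ contains all coordinates. The group $SR$ acts faithfully on $\p$ as a real algebraic group. The elements of $S$ change a monomial only by terms of lower degree. We view $SR$ as a matrix group and write $|g|=\max\{\|g\|,\|g^{-1}\|\}$.

Let $T$ be a measure preserving transformation, let $c$ be a measurable function with values in a matrix group, and let $c^m(x)=c(T^{m-1}x)\cdots c(x)$. We say that $c$ is {\em subexponential} if there are a central element $z$ and sets $G$ of measure arbitrarily close to $1$ such that for each $\e>0$ and some $C=C(G,\e)$
\begin{equation}\label{subexp}
|z^{-m}c^m(x)|\le Ce^{\e m}\quad\text{whenever }x\in G,\ T^mx\in G,\ m\ge0.
\end{equation}
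This property is preserved by measurable cohomology and by algebraic representations.

\section{Statements of results}

\begin{assumptions}\label{ass} In this section,\\
$A=\Z^q\times\R^p$ with $p+q\ge2$, and $M$ is a closed connected manifold,\\
$\a$ is a locally free $\Ci$ action of $A$ on $M$ with an Anosov element $a_0$,\\
$\mu$ is an $\a$-invariant smooth volume of total mass one,\\
$B\subset A$ is a discrete subgroup isomorphic to $\Z^2$ and exponentially mixing for $\mu$.
\end{assumptions}

\begin{theorem}[Regularity of invariant sections]\label{reg}
Under Assumptions \ref{ass}, every measurable invariant section of every linear extension of $\a$ coincides almost everywhere with a $\Ci$ section. In particular, the Oseledets splitting of every linear extension is $\Ci$.
\end{theorem}

\begin{theorem}[Global rigidity of $\Z^k$ actions]\label{main}
Under Assumptions \ref{ass} with $A=\Z^k$, the action $\a$ is $\Ci$ conjugate to an action by affine automorphisms of an infranilmanifold.
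\end{theorem}

In the next statement no invariant volume is assumed. Rank one factors of affine actions are understood as in \cite[Section 2.5]{RHW}.

\begin{corollary}\label{char}
For a $\Ci$ action $\a$ of $\Z^k$ on a closed connected manifold the following are equivalent.

\noindent{\bf (1)} $\a$ is $\Ci$ conjugate to an affine action on an infranilmanifold which has a hyperbolic element and no rank one factors.

\noindent{\bf (2)} Some subgroup $B\cong\Z^2$ contains a transitive Anosov diffeomorphism $f$ and is exponentially mixing for the measure of maximal entropy of $f$.

\noindent{\bf (3)} Some subgroup $B\cong\Z^2$ contains a transitive Anosov diffeomorphism $f$, preserves the equilibrium state of $f$ for some H\"older potential, and is exponentially mixing for it.
\end{corollary}

\begin{theorem}[Actions of $\Z^q\times\R^p$]\label{flows}
Suppose that Assumptions \ref{ass} hold.

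\noindent{\bf (1)} The action preserves a complete $\Ci$ connection with parallel torsion and curvature. Hence $M=\Gamma\backslash G/H$, where $G$ is a Lie group, $H$ is a closed subgroup, and $\Gamma$ is a discrete subgroup, and each $\a(a)$ is induced by an element of $G$ normalizing $\Gamma$.

\noindent{\bf (2)} Suppose in addition that each $E^\la$ has a measurable invariant conformal structure, for example that it is one-dimensional. Then $\a$ is $\Ci$ conjugate to an affine action on a double coset space $\Gamma\backslash G'/K$, where $K$ is compact and $\Gamma$ is a cocompact lattice in $G'$.
\end{theorem}

\begin{remark}
For $p>0$ we do not prove that the isotropy group can be taken compact without the additional assumption in {\em (2)}. In the proof of Theorem \ref{reg}, the rank of $B$ is used only to ensure that its linear span contains a nonzero vector in each Lyapunov hyperplane.
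\end{remark}

\section{Normal forms for the action}

From now on Assumptions \ref{ass} are in force, except in the proof of Corollary \ref{char}. We first note that every open cone contains an ergodic element of $A$. Indeed, let $a$ lie outside the Lyapunov hyperplanes. By Pesin's version of the Hopf argument, the group generated by $a$ and $\R^p$ has at most countably many ergodic components. The mixing group $B$ permutes them, so there is only one. By the spectral theorem, $a+t$ is then ergodic for almost every $t\in\R^p$.

The next proposition is a version of the resonance normal form of \cite{K} for the whole action and for a linear extension.

\begin{proposition}\label{NF}
Let $\Si$ be closed and let $\E$ be a linear extension. There is a measurable family of $\Ci$ vector bundle isomorphisms $\h_x:\E|_{W^\Si(x)}\to V\times F$, with $\h_x(x)=0$, which has the following properties at typical points.

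\noindent{\bf (1)} $P(a,x)=\h_{ax}\circ\a(a)\circ\h_x^{-1}$ is in $R$, and $P(a,\cdot)$ is subexponential over $\a(a)$ with the central element $z_a$.

\noindent{\bf (2)} If $\Si'\subset\Si$ is closed, then $\h_x$ maps $W^{\Si'}(x)$ onto $V^{\Si'}$.

\noindent{\bf (3)} If $y\in W^{\Si'}(x)$, then $\h_x\circ\h_y^{-1}=n_{x,y}\,r_{x,y}$, where $r_{x,y}\in R$, $n_{x,y}\in S$, and all weights of $\log n_{x,y}$ lie in $C(\Si')$.
\end{proposition}

\begin{proof}
By restriction to sub-leaves it suffices to consider $\Si=\Si_a$, where $a$ is ergodic and no nonzero weight of a monomial vector field vanishes on $a$. Such elements exist in each Weyl chamber, since only finitely many of these weights vanish somewhere in a given closed subcone.

We add to $A$ the flow which scales the fibers of $\E$. Then $A\times\R$ acts on the closed manifold $\mathbb P(\E\oplus\R)$ and preserves $\mu$, placed on the zero section. For $t$ negative and large, the stable manifold of $\hat a=(a,t)$ at $x$ is $\E|_{W^\Si(x)}$. By \cite[Theorem 2.5 and Corollary 2.4]{KS17} these manifolds have measurable $\Ci$ charts in which $\hat a$ and all commuting diffeomorphisms preserving $\mu$ are sub-resonance polynomials. Moreover, the transition maps between charts on the same leaf are such polynomials up to translation.

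Give each coordinate the degree equal to the absolute value of its exponent. The cited theorem says that the space of polynomials of degree at most $D$ depends only on the leaf and is invariant under $A\times\R$. These spaces embed into the bundle of leafwise jets of sufficiently high order, which is a quotient of a continuous jet bundle on the manifold. Hence they have Oseledets splittings, and these are compatible with multiplication. For each Lyapunov functional $\nu$ of the leaf we measurably choose polynomials of degree at most $|\nu(\hat a)|$ which have exponent $\nu$ under pull-back and whose differentials at $x$ form a basis dual to the Lyapunov space. They define a new chart $\h_x$, since they differ from the old one by a sub-resonance polynomial with invertible linear part. The scaling flow fixes $x$, so the new coordinates are homogeneous along the fibers, of degree $0$ or $1$. Thus $\h_x$ is a bundle isomorphism. The monomials in the new coordinates form a basis adapted to the Oseledets splitting. So $P(c,x)\in R$ for all $c$, and the Oseledets and Egorov theorems give (1).

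By a {\em Lusin set} we mean a compact set $G$ satisfying \eqref{subexp} on which $\h_x^{-1}$ depends continuously on $x$, in the $\Ci$ topology on compact sets. A typical orbit visits a sufficiently large Lusin set with frequency above $1/2$. So the gaps between visits are sublinear, and two typical orbits have infinitely many common visits.

Let $\Si'$ be negative on $c$. Since $\Si'$ is closed, $R$ preserves $V^{\Si'}$. By (1), $P(mc,x)$ contracts compact subsets of $V^{\Si'}$ exponentially along the visits. Hence $\h_x^{-1}(V^{\Si'})$ lies in $W^{\Si'}(x)$. These manifolds have the same dimension, and compact subsets of the leaf are contracted to its base point, so they coincide. This proves (2).

The transition map $\h_x\circ\h_y^{-1}$ preserves the filtration of $\p$ by degree. On the associated graded space it induces a map $r_{x,y}$, which lies in $R$ by the choice of $a$. The remaining factor $n_{x,y}$ is unipotent, and its logarithm is a polynomial vector field. Let $x_m=\a(mc)x$ and $y_m=\a(mc)y$. Then
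$$
n_{x_m,y_m}=P(mc,x)\,n_{x,y}\,P(mc,x)^{-1}.
$$
Along common visits to a Lusin set we have $\h_{x_m}(y_m)\to0$, so the transition maps, and hence $n_{x_m,y_m}$, tend to the identity. By (1), a component of $\log n_{x,y}$ of weight $\nu$ is multiplied in norm by $e^{m\nu(c)+o(m)}$. So it vanishes if $\nu(c)>0$. For each $\nu\notin C(\Si')$ there is such a $c$ with $\Si'$ negative on $c$, and (3) follows.
\end{proof}

For typical $x,y$ on the same leaf of $W^\Si$ we define the {\em transport}
$$
\tau_{x,y}=\h_x^{-1}\circ n_{x,y}\circ\h_x .
$$
It is an automorphism of $\E$ over the leaf, with $\tau_{x,y}(x)=y$ and $\h_x\circ\tau_{x,y}^{-1}=r_{x,y}\h_y$. The group $\h_x^{-1}S\,\h_x$ depends only on the leaf, and $\tau_{x,y}$ is its only element which carries the family of charts $R\h_x$ to $R\h_y$. It follows that $\tau_{x,y}$ maps $W^{\Si'}(x)$ onto $W^{\Si'}(y)$ for each closed $\Si'\subset\Si$, and that
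\begin{equation}\label{coc}
\tau_{y,z}\tau_{x,y}=\tau_{x,z},\quad r_{x,y}r_{y,z}=r_{x,z},\quad r_{ax,ay}=P(a,x)\,r_{x,y}\,P(a,y)^{-1}.
\end{equation}

\begin{lemma}\label{ac}
{\bf (1)} Let $\Si=\chi\cup\Si'$, where $\chi$ vanishes and $\Si'$ is negative on some $b\in\R^k$. Then $S=S_\chi\ltimes S'$, where $S_\chi$ has weights in the ray of $\chi$ and $S'$ has weights negative on $b$. In the chart $\h_x$, typical leaves of $W^{\Si'}$ are fibers of the linear projection $V\to V^\chi$, and $S'$ preserves each fiber.

\noindent{\bf (2)} For each closed $\Si$, the conditional measures of $\mu$ on $W^\Si$ are equivalent to the leaf volume.
\end{lemma}

\begin{proof}
Each nonzero element of $C(\Si)$ either lies in the ray of $\chi$ or is negative on $b$, which gives the decomposition. The monomials $v^s$ whose weight vanishes on $b$ are exactly those in the coordinates of $V^\chi$, and no monomial $v^s$ has weight positive on $b$. So $SR$ preserves the algebra of polynomials on $V^\chi$, and $S'$ acts on it trivially. Now (1) follows from Proposition \ref{NF}.

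For stable manifolds (2) is standard, see \cite{LY}. By (1) and Fubini's theorem it passes from $\Si$ to $\Si\setminus\chi$ whenever $\chi$ spans an extremal ray of $C(\Si)$. Every closed set is obtained from some $\Si_a$ by such steps.
\end{proof}

In particular, almost every point of a typical leaf, with respect to the leaf volume, is typical.

\begin{lemma}\label{polyn}
Let $\chi\subset\Si$, let $Y$ be a finite dimensional algebraic representation of $R$, and let $\phi_x:V^\chi\to Y$ be a measurable family of $\Ci$ maps such that $\phi_{ax}\circ P(a,x)=P(a,x)\cdot\phi_x$. Then the $\phi_x$ are polynomials of bounded degree, and they commute with all $z_a$.
\end{lemma}

\begin{proof}
Take $c$ with $\chi(c)<0$ and write $\phi_x=P(mc,x)^{-1}\cdot\phi_{x_m}\circ P(mc,x)$. Consider the times at which $x_m$ is in a Lusin set on which $\phi$ is also continuous. The outer factor is at most $e^{Cm}$. The inner map is a polynomial of degree at most $d_0$ with coefficients at most $e^{-\kappa m}$, where $C,d_0,\kappa>0$ are fixed. So the derivatives of $\phi_x$ of order $n$ on any ball are $O(e^{Cm-\kappa mn/d_0})$, and they vanish for large $n$. Thus $\phi$ is an invariant section of a finite dimensional bundle, and it lies in the part with zero Lyapunov functional.
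\end{proof}

\section{Proof of Theorem \ref{reg}}

\subsection{An entropy lemma}
For a finite partition $\pi$ we write $\pi_i^j=\bigvee_{t=i}^jT^{-t}\pi$. We denote entropy by $H$ and mutual information by $I$.

\begin{lemma}\label{record}
Let $T$ be an automorphism of a Lebesgue probability space $X$, and let $\A$ be a $\sigma$-algebra such that $T^{-n}\A$ increases to the full $\sigma$-algebra. Let a closed group $R\subset GL(m_0,\R)$ act continuously on a Polish space $Z$. Let $c:X\to R$ be subexponential and $T^{-1}\A$-measurable, and let $s:X\to Z$ be measurable with $s(Tx)=c(x)s(x)$. Suppose that for each $n$ we have $s=\rho_ns_n$, where $\rho_n:X\to R$ is measurable, $s_n$ is measurable with respect to a $\sigma$-algebra $\B_n$, and

{\em (i)} $n^{-1}\log|\rho_n|\to0$ in measure,

{\em (ii)} $I(\pi_0^n\,;\B_n)=o(n)$ for each finite partition $\pi$.

\noindent Then $s$ is $\A$-measurable.
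\end{lemma}

\begin{proof}
Take a finite partition of $Z$ whose boundaries have measure zero for the distribution of $s$, and let $\zeta$ be its pull-back by $s$. Such partitions generate the $\sigma$-algebra of $s$, so it suffices to show that $H(\zeta|\A)\le3\delta$ for each $\delta>0$. The assumptions persist when $T$ is replaced by a power, so we may assume that $H(\zeta|T^{-1}\A)<\delta$.

We choose the parameters in the following order. Take $\e>0$ small in terms of $\delta$, $\zeta$, and $m_0$. Take $G$ of measure above $1-\e$ and $C$ as in \eqref{subexp}. Take $N$ large and set $\kappa=e^{-3\e N}$. The functions $c_i(x)=c^i(T^{-i}x)$ are $\A$-measurable. So there is a finite partition $\pi\subset\A$ with $H(\zeta|T^{-1}\pi)<\delta$ for which each $c_i$, $0\le i<N$, has a $\pi$-measurable approximation $\hat c_i$ satisfying $\|\hat c_ic_i^{-1}-\Id\|\le\kappa$ outside a set of measure $\e$. Finally, $n$ will tend to infinity.

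\vskip.1cm
{\em Recording the cocycle.} Let $u_j=z^{-j}c^j(x)\rho_n(x)$, so that $s(T^jx)=z^ju_js_n(x)$. A multiple $j\in[0,n]$ of $N$ is {\em good} for $x$ if $x\in G$, $T^jx\in G$, and $|\rho_n(x)|\le e^{\e n}$. For each good $j$ we choose $\gamma_j\in R$ with
$$
\|\gamma_ju_j^{-1}-\Id\|\le\kappa
$$
as follows. A maximal $\kappa/t$-separated subset of $\{g\in R:|g|\le t\}$ has at most $(3t^2/\kappa)^{m_0^2}$ elements, and it approximates every element of this set in the above sense. We use it with $t=e^{\e n}$ to choose $\gamma_0$. If $j'$ is the good time preceding $j$, then $|u_j\gamma_{j'}^{-1}|\le2Ce^{\e(j-j')}$. We approximate this element in the same way and multiply the result by $\gamma_{j'}$.

Let $\gamma$ be the partition given by the set of good times and the elements $\gamma_j$. Multiplying the numbers of choices, we obtain for large $N$ and $n$
\begin{equation}\label{cost}
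H(\gamma)\le8m_0^2\,\e n\le\delta n.
\end{equation}

{\em Recovering $\zeta$.} Let $t=j+i<n$, where $N$ divides $j$ and $0\le i<N$. If $j$ is good, the point $\hat c_i(T^tx)\,z^j\gamma_j\,s_n(x)$ is determined by $T^{-t}\pi\vee\gamma\vee\B_n$. It is the image of $s(T^tx)$ under
$$
(\hat c_ic_i^{-1})\cdot c_i\,(\gamma_ju_j^{-1})\,c_i^{-1},
$$
where $c_i$ and $\hat c_i$ are evaluated at $T^tx$. If $T^tx\in G$ and $\hat c_i$ is accurate, this element is within $O(C^2e^{-\e N})$ of the identity. Almost every value of $s$ is interior to its cell. So for large $N$ the two points lie in the same cell, except on a set of measure $O(\e)$. By Fano's inequality,
\begin{equation}\label{fano}
H(T^{-t}\zeta\mid T^{-t}\pi\vee\gamma\vee\B_n)\le\delta,\qquad0\le t<n.
\end{equation}

{\em Conclusion.} Let $\pi^-=\pi_{-\infty}^0$ and $h=H(T^{-1}\pi|\pi^-)$. Using (ii) and \eqref{cost}, then the chain rule, and then \eqref{fano}, we get
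$$
\begin{aligned}
nh-\delta n-o(n)&\le H(\pi_1^n\mid\pi\vee\gamma\vee\B_n)=\sum_{t=0}^{n-1}H(T^{-t-1}\pi\mid\pi_0^t\vee\gamma\vee\B_n)\\
&\le\delta n+\sum_{t=0}^{n-1}H(T^{-1}\pi\mid\pi_{-t}^0\vee\zeta).
\end{aligned}
$$
Hence $h-H(T^{-1}\pi|\pi^-\vee\zeta)\le2\delta$. By symmetry of conditional mutual information, the left side equals $H(\zeta|\pi^-)-H(\zeta|\pi^-\vee T^{-1}\pi)$. Since $\pi^-\subset\A$, we conclude that $H(\zeta|\A)\le H(\zeta|\pi^-)\le3\delta$.
\end{proof}

\subsection{Equidistribution of long leaves}
This is where the rate of mixing is used.

\begin{lemma}\label{equi}
Let $b_0\ne0$ be in the linear span of $B$, and let $\eta$ be a measurable partition subordinate to $W^{\Si_{b_0}}$ with relatively compact atoms. There are $b\in B$ and $\theta>0$ with the following property. If $\q_m$ is a partition of $M$ into $O(r^{-d})$ sets of diameter at most $r=e^{-\theta m}$, then
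$$
I(\q_m\,;\a(mb)^{-1}\eta)=o(m).
$$
\end{lemma}

\begin{proof}
Let $\theta_0>0$ be small compared with $\vartheta/(l+d)$ and with the numbers $|\la(b_0)|/\|b_0\|$, $\la\in\Si_{b_0}$. Choose $b\in B$ close to $b_0$ in direction, and let $g=\a(-b)$ and $\theta=\theta_0\|b\|$. We can arrange that the exponents of $g$ exceed $2\theta$ along $W^{\Si_{b_0}}$ and that all its other exponents are less than $\theta$. Let $u$ be the dimension of this foliation and let $J$ be the sum of the exponents along it.

Fix a small $\e>0$ and a Pesin set $\Lambda$ for $g$. In Lyapunov charts $g$ is $\e$-close in $C^1$ to a block diagonal linear map. For $x\in\Lambda$ and $0\le j\le m$, the size and the distortion of the chart at $g^jx$ are controlled by $\mathrm{const}\cdot e^{\e m}$, see \cite{LY}. Below $C$ denotes constants independent of $\e$ and $m$, and $m$ is large in terms of all other choices.

Let $D$ be a compact disc in a typical leaf, containing in its interior the closure of an atom $D'$ of $\eta$. A tubular neighborhood of $D$ is smoothly foliated by parallel discs $D_v$, $v\in\R^{d-u}$. We use those with $|v|\le\delta=r^3$. For $Q\in\q_m$ we claim that
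\begin{equation}\label{upper}
\vol_D(D'\cap\Lambda\cap g^{-m}Q)\le e^{C\e m}r^d.
\end{equation}

Let $x\in D'\cap\Lambda$. In the chart at $x$, the disc $D_v$ contains a graph over the $r$-ball in the fast direction, with slope at most $1$ and with value $O(\delta)$ at the origin. We apply $m$ graph transforms, restricting each time to the $r$-ball. The slope stays at most $1$, and the value at the origin stays below $\delta e^{(\theta+C\e)m}\ll r$. Pulling back the last graph we obtain a disc $D_v(x)\subset D_v$ whose first $m$ iterates stay within $C_0r$ of the orbit of $x$, where $C_0$ is a constant. Since the Jacobian of $g^m$ on it is at most $e^{(J+C\e)m}$,
$$
\vol\,D_v(x)\ge r^ue^{-(J+C\e)m}.
$$
On the other hand, the points of $D$ whose first $m$ iterates stay within $3C_0r$ of the orbit of $x$ lie on the local fast unstable manifolds, where this Jacobian is at least $e^{(J-C\e)m}$. So they form a set of volume at most $r^ue^{-(J-C\e)m}$.

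Take a maximal $(m,3C_0r)$-separated subset of $D'\cap\Lambda\cap g^{-m}Q$, with $L$ points. Then the left side of \eqref{upper} is at most $Lr^ue^{-(J-C\e)m}$. For each $v$ the corresponding discs $D_v(x)$ are disjoint and lie in $g^{-m}Q^+$, where $Q^+\supset Q$ is a ball of radius $Cr$. Integrating over $v$, we obtain for $U=\bigcup_{|v|\le\delta}D_v$
$$
\mu(U\cap g^{-m}Q^+)\ge\delta^{d-u}\,Lr^ue^{-(J+C\e)m}.
$$
We apply \eqref{mix} to bump functions which dominate the indicators of $U$ and $Q^+$ and have $C^l$ norms $O(\delta^{-l})$. The error is $O(\delta^{2d})$ by the choice of $\theta_0$, so $\mu(U\cap g^{-m}Q^+)=O(\delta^{d-u}r^d)$. Comparing these estimates gives \eqref{upper}.

By Lemma \ref{ac}, the conditional measure $\nu$ on $D'$ has a density. Let $\Lambda'$ be a subset of $D'\cap\Lambda$ on which the density is bounded. Then \eqref{upper} yields
$$
H_\nu(g^{-m}\q_m)\ge\nu(\Lambda')\,(d\theta m-C\e m-O(1)).
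$$
Since $\nu(\Lambda')$ can be taken close to $1$ and $\e$ is arbitrary, Fatou's lemma gives $H(g^{-m}\q_m|\eta)\ge d\theta m-o(m)$. As $H(\q_m)\le d\theta m+O(1)$, the lemma follows by invariance of $\mu$.
\end{proof}

The proof applies also for $u=0$, and shows that this case cannot occur.

\subsection{Parallel objects}
Fix a closed set $\Si$, a linear extension, and the charts of Proposition \ref{NF}. Let $R$ act continuously on a Polish space $Z$. A measurable map $s:M\to Z$ is {\em equivariant} if $s(ax)=P(a,x)s(x)$. It is {\em parallel along $W^{\Si'}$} if $s(x)=r_{x,y}s(y)$ for all typical $x,y$ on the same leaf of $W^{\Si'}$. In other words, the object described by $s$ in the charts is preserved by the transport.

\begin{proposition}\label{par} Let $s$ be equivariant.

\noindent{\bf (1)} If $Z$ is a finite dimensional algebraic representation of $R$, then $s$ is parallel along $W^\Si$.

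\noindent{\bf (2)} Let $\Si=\chi\cup\Si_{b_0}$, where $b_0\ne0$ is in the span of $B$ and $\chi(b_0)=0$. If $s$ is parallel along $W^{\Si_{b_0}}$, then it is parallel along $W^\chi$.
\end{proposition}

\begin{proof}
Given a measurable partition subordinate to a sub-foliation of $W^\Si$, we can measurably choose a typical point $x_*$ in almost every atom and replace $\h_x$ by $r_{x_*,x}\h_x$. By \eqref{coc}, the new charts have $r_{x,y}=\Id$ on the atoms.

Let $W$ be $W^\Si$ in case (1) and $W^\chi$ in case (2). Take an ergodic $T=\a(a)$ expanding $W$ and an increasing partition $\xi$ subordinate to $W$, and make the above change of charts for $\xi$. By \eqref{coc}, $c=P(a,\cdot)$ is then constant on the atoms of $T^{-1}\xi$. We apply Lemma \ref{record} with the $\sigma$-algebra $\A$ of $\xi$. It will show that $s$ is constant on the atoms of $\xi$. By equivariance, $s$ is then parallel on the atoms of each $T^n\xi$, and so along $W$. It remains to verify (i) and (ii).

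In case (1) the orbits of $R$ in $Z$ are locally closed. By ergodicity $s$ takes values in one orbit, so $s=\rho\,s_0$ with $s_0$ constant and $\rho$ measurable. We take $\rho_n=\rho$ and the trivial $\B_n$.

In case (2) take $\eta$, $b$, and $\theta$ as in Lemma \ref{equi}. The change of charts for $\eta$ shows that $s=\rho\,s'$, where $s'$ is $\eta$-measurable and $\rho:M\to R$ is measurable. Let $m=Kn$, where $K$ is a fixed integer with $e^{\theta K}>\max\|DT\|$. Writing $x_m=\a(mb)x$, we have $s=\rho_ns_n$ with
$$
\rho_n(x)=P(mb,x)^{-1}z_b^m\,\rho(x_m),\qquad s_n(x)=z_b^{-m}s'(x_m).
$$
Then (i) holds by Proposition \ref{NF}(1), and $s_n$ is measurable with respect to $\B_n=\a(mb)^{-1}\eta$. The diameters of the partitions $T^j\q_m$, $0\le j\le n$, tend to zero uniformly. So for each finite partition $\pi$ we have $H(\pi_0^n|\q_m)\le\sum_jH(\pi|T^j\q_m)=o(n)$. Hence by Lemma \ref{equi}
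$$
I(\pi_0^n\,;\B_n)\le I(\q_m\,;\B_n)+H(\pi_0^n|\q_m)=o(n),
$$
which is (ii).
\end{proof}

We will apply the proposition to two objects. The first is an invariant section $\sigma$ of $\E$, read in the charts as a point of $F$. Part (1) gives
\begin{equation}\label{sigma}
\sigma(y)=\tau_{x,y}\,\sigma(x)\quad\text{for typical }x\text{ and }y\in W^\Si(x).
\end{equation}
The second is the transport along $W^\chi$ for a coarse class $\chi\subset\Si$. We define
$$
t^\chi_x:V^\chi\to S,\qquad t_x^\chi(v)=n_{x,y},\quad\text{where }\h_x(y)=v.
$$
By Lemma \ref{ac} this map is defined almost everywhere, and $t^\chi_x(v)$ sends $0$ to $v$. So $t^\chi_x$ is a point of the Polish space of measurable maps $V^\chi\to S$ with local convergence in measure. The group $R$ acts on this space continuously by $(r\cdot t)(v)=r\,t(r^{-1}v)\,r^{-1}$, and $x\mapsto t^\chi_x$ is equivariant. With $g=\tau_{x,y}$, the equality $t^\chi_x=r_{x,y}\cdot t^\chi_y$ means that $\tau_{y,gz}=g\,\tau_{x,z}\,g^{-1}$ for almost every $z\in W^\chi(x)$. By \eqref{coc} this is equivalent to
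\begin{equation}\label{mult}
\tau_{x,gz}=g\,\tau_{x,z}\quad\text{for almost every }z\in W^\chi(x).
\end{equation}

\subsection{Smoothness along coarse Lyapunov leaves}
A measurable map is called {\em smooth along} a foliation if on almost every leaf it coincides almost everywhere with a $\Ci$ map.

\begin{proposition}\label{coarse}
Every measurable invariant section $\sigma$ of every linear extension is smooth along each $W^\chi$.
\end{proposition}

\begin{proof}
Since $B$ has rank two, its span contains a vector $b_0\ne0$ with $\chi(b_0)=0$. Let $\Si'=\Si_{b_0}$. The set $\Si=\chi\cup\Si'$ is closed, and we use its charts and the decomposition $S=S_\chi\ltimes S'$ of Lemma \ref{ac}. We identify maps of the leaf with their expressions in the chart $\h_x$.

First we show that $t^\chi$ is parallel along $W^{\Si'}$. Let $y\in W^{\Si'}(x)$ be typical, so that $g=\tau_{x,y}\in S'$ by Proposition \ref{NF}(3). For almost every $z\in W^\chi(x)$ the points $z$ and $gz\in W^\chi(y)$ are typical. By Lemma \ref{ac} they lie on the same leaf of $W^{\Si'}$. Hence $\tau_{z,gz}\in S'$, where we use that $S'$ is normal in $SR$ and so does not depend on the base point. By \eqref{coc},
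$$
g^{-1}\tau_{y,gz}\,g=g^{-1}\tau_{z,gz}\,\tau_{x,z}.
$$
The left side lies in $S_\chi$, since $g$ carries the charts at $x$ to those at $y$. Also $\tau_{x,z}\in S_\chi$. These two elements of $S_\chi$ agree modulo $S'$, so they are equal, as required.

By Proposition \ref{par}(2), $t^\chi$ is parallel along $W^\chi$. Write $t=t^\chi_x$ and consider
$$
U=\{g\in S_\chi:\ t(gv)=g\,t(v)\text{ for almost every }v\in V^\chi\}.
$$
This is a closed subgroup, and by \eqref{mult} it contains $t(v)$ for almost every $v$. So the orbit $U(0)$ has full measure in $V^\chi$. It is a countable union of orbits of the identity component $U^0$, hence one of these orbits is open. Orbits of a connected unipotent group are closed, so $U^0$ is transitive on $V^\chi$.

By Fubini's theorem there is $v_0$ such that $t(gv_0)=g\,t(v_0)$ for almost every $g\in U^0$. Applying this to $g$ and $gh$, where $h$ fixes $v_0$, we see that the stabilizer of $v_0$ is trivial. Thus $g\mapsto gv_0$ is a diffeomorphism from $U^0$ to $V^\chi$, and $t$ coincides almost everywhere with a smooth map. Now \eqref{sigma} shows that $\sigma$ is smooth along $W^\chi$.
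\end{proof}

\subsection{Smoothness along stable and unstable leaves}

\begin{proposition}\label{stable}
Every measurable invariant section $\sigma$ of every linear extension $\E$ is smooth along $W^s$ and along $W^u$.
\end{proposition}

\begin{proof}
By symmetry it suffices to consider $W^s$. We now use the charts for $\Si=\Si_{a_0}$. Let $\chi_1,\dots,\chi_m$ be the coarse classes in $\Si$, and let $\chi$ be one of them.

We claim that $t^\chi_x$ is smooth. Through $\h_x$, we view $\p$ as a space of sections of $\R\oplus\E^*$ over the leaf $W^s(x)$. This space does not depend on the base point. Each typical point $y$ of the leaf defines a decomposition of $\p$ by weights, with projections $\Pi^\nu_y$. The transport $\tau_{x,y}$ carries the decomposition at $x$ to the one at $y$, and changes each monomial only by terms of lower degree. Therefore it acts on $\p$ as
\begin{equation}\label{proj}
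\sum\nolimits_\nu\Pi^\nu_y\,\Pi^\nu_x.
\end{equation}
Let $\mathcal J$ be the bundle of $n$-jets of sections of $\R\oplus\E^*$ over $M$, which is a linear extension. For large $n$ and any $y$ in the leaf, $\p$ embeds into the space of leafwise $n$-jets at $y$, which is a quotient of $\mathcal J_y$. By Proposition \ref{NF}(1), for typical $y$ the $\Pi^\nu_y$ are induced by the Oseledets projections of $\mathcal J_y$. These projections are invariant sections of $\End(\mathcal J)$, so they are smooth along $W^\chi$ by Proposition \ref{coarse}. Their smooth versions preserve the kernel of the quotient map and the image of $\p$ at almost every point of $W^\chi(x)$, and hence at every point. So the $\Pi^\nu_y$ are smooth in $y\in W^\chi(x)$, and the claim follows from \eqref{proj}.

By Lemma \ref{polyn}, $\log t^\chi_x$ is a polynomial of bounded degree commuting with all $z_a$. So it takes values in a finite dimensional algebraic representation of $R$, and by Proposition \ref{par}(1) it is parallel along $W^s$. Thus \eqref{mult} holds for all typical $y\in W^s(x)$. We apply it successively to $\chi_1,\dots,\chi_m$. For almost every $v=(v_1,\dots,v_m)\in V$ we obtain
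$$
n_{x,y}=t^{\chi_1}_x(v_1)\cdots t^{\chi_m}_x(v_m),\quad\text{where }\ \h_x(y)=\Theta(v):=t^{\chi_1}_x(v_1)\cdots t^{\chi_m}_x(v_m)\,(0).
$$
The polynomial map $\Theta:V\to V$ commutes with all $z_a$ and has linear part $\Id$. So it is triangular with respect to the degrees of the coordinates, and is a diffeomorphism. Hence $\tau_{x,y}$ is smooth in $y\in W^s(x)$, and so is $\sigma(y)$ by \eqref{sigma}.
\end{proof}

\subsection{Uniform bounds}
The next proposition completes the proof of Theorem \ref{reg}. It uses the uniform hyperbolicity of $f=\a(a_0)$, and it does not use mixing or higher rank.

\begin{proposition}\label{uniform}
A measurable invariant section $\sigma$ of a linear extension which is smooth along $W^s$ and $W^u$ coincides almost everywhere with a $\Ci$ section.
\end{proposition}

\begin{proof}
We may assume that $\sigma$ is invariant under all of $A$ on an invariant set of full measure. Let $\sigma^s$ and $\sigma^u$ be its smooth versions on the stable and unstable leaves. The set $Y$ of points at which both are defined and equal to $\sigma$ is $A$-invariant and has full measure.

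We identify the local stable leaves with the unit ball by rescaled exponential maps, and trivialize $\E$ over them with uniform bounds on all derivatives. Replacing $f$ by a power, we may assume that it is given in these charts by maps $F_x$ of the ball to itself with $\|DF_x\|\le1/2$. Let $\sigma_x$ be $\sigma^s$ in the chart at $x$. Invariance gives $\sigma_x=L_x\cdot(\sigma_{fx}\circ F_x)$, where the matrix functions $L_x$ and the maps $F_x$ are uniformly bounded in each $C^n$. Hence for every sufficiently large $n$ there is $C_n$ such that
\begin{equation}\label{LY}
\|D^n\sigma_x\|_0\le\tfrac14\|D^n\sigma_{fx}\|_0+C_n\|\sigma_{fx}\|_{C^{n-1}}.
\end{equation}

By interpolation, $C_n\|\phi\|_{C^{n-1}}\le\frac18\|D^n\phi\|_0+C'\|\phi\|_0$ for all smooth $\phi$ on the ball. If a set $\Omega$ is $\delta$-dense in the ball, then $\|\phi\|_0\le\sup_\Omega\|\phi\|+\delta\|\phi\|_{C^1}$. So for some $\delta=\delta(n)>0$ and all such $\Omega$,
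\begin{equation}\label{interp}
C_n\|\phi\|_{C^{n-1}}\le\tfrac14\|D^n\phi\|_0+2C'\sup\nolimits_\Omega\|\phi\|.
\end{equation}

By a {\em plaque} we mean a compact piece of the $\R^p$-orbit of a local unstable leaf. By local product structure, there are finitely many plaques whose union meets every local stable leaf in a $\delta$-dense set. We choose them so that almost every point of each plaque is in $Y$. On each of them $\sigma^u$ is continuous, and so it is bounded on their union by some number $K$. The stable holonomies are absolutely continuous. Therefore, for almost every $x$, all intersections of its stable leaf with these plaques belong to $Y$. At these points $\sigma^s=\sigma^u$, and thus $\|\sigma_x\|\le K$ on a $\delta$-dense set. Now \eqref{LY} and \eqref{interp} give
$$
\|D^n\sigma_x\|_0\le\tfrac12\|D^n\sigma_{fx}\|_0+2C'K\quad\text{for almost every }x.
$$
We iterate this inequality along the times at which $f^jx$ returns to a set where the finite measurable function $\|D^n\sigma_x\|_0$ is bounded. This yields $\|D^n\sigma_x\|_0\le4C'K$, and then \eqref{interp} bounds the lower derivatives. Thus all derivatives of $\sigma^s$ are bounded uniformly on almost all stable leaves. The same holds for $\sigma^u$ on unstable leaves and, by invariance, on plaques.

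Two nearby points of a suitable full measure set can be joined by a short path made of a stable segment, a segment in a plaque, and another stable segment, with corners in $Y$. Hence $\sigma$ is uniformly continuous on this set and extends to a continuous section. By the Arzel\`a--Ascoli theorem, the extension is uniformly $\Ci$ along all stable leaves and all plaques. So it is $\Ci$ by Journ\'e's lemma \cite{J}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{flows} and Corollary \ref{char}}

\subsection{The invariant connection}\label{conn}
By Theorem \ref{reg}, the Oseledets projections of $TM$ are $\Ci$. So the bundles $E^\la$, and their sums $E^s$ and $E^u$, are $\Ci$. Consider the connections on $TM$ which preserve each $E^\la$, for which the generating fields $Y$ of $\R^p$ are parallel, and which satisfy $\nabla_YX=[Y,X]$ for these fields. They are the sections of an affine bundle modeled on
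$$
\E_0=\bigoplus_{\la,\la'\in\Delta}(E^\la)^*\otimes\End(E^{\la'}).
$$
This affine bundle is the level set $\{\ell=1\}$ in a linear extension $\E$ with an invariant linear functional $\ell$ whose kernel is $\E_0$. The Lyapunov functionals of $\E_0$ are $-\la\ne0$. Hence the zero Lyapunov space of $\E$ is a line transverse to $\E_0$, and it defines a measurable invariant connection $\nabla$. By Theorem \ref{reg}, $\nabla$ is $\Ci$.

\subsection{Proof of Theorem \ref{main}}
The Anosov diffeomorphism $f$ preserves a volume and so is transitive. We use the theorem of Benoist and Labourie \cite{BL}: {\em a transitive $\Ci$ Anosov diffeomorphism which has $\Ci$ stable and unstable distributions and preserves a $\Ci$ connection is $\Ci$ conjugate to a hyperbolic automorphism of an infranilmanifold.} A homeomorphism commuting with such an automorphism is affine \cite{W}. Hence the same conjugacy makes all of $\a$ affine. \qed

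\subsection{Proof of Corollary \ref{char}}
We recall the higher rank trick of Katok and Spatzier \cite{KtSp94}. Let $f$ and $h$ be independent elements of an exponentially mixing group. Suppose that $\phi$ and $\psi$ are H\"older and
\begin{equation}\label{trick}
\phi\circ h-\phi=\psi\circ f-\psi.
\end{equation}
Then $\phi-\int\phi\,d\mu=u\circ f-u$ for some $u\in L^2(\mu)$. Indeed, assume that $\int\phi\,d\mu=0$. By \eqref{trick} the sum $\sum_{n\in\Z}\int\phi\cdot(\phi\circ f^nh^m)\,d\mu$ does not depend on $m$, and by mixing it tends to zero as $m\to\infty$. So it vanishes for $m=0$. As the correlations decay exponentially, the Birkhoff sums of $\phi$ are bounded in $L^2$, and $\phi$ is a coboundary.

Clearly (2) implies (3). Assume (3), and let $\mu$ be the equilibrium state of a potential $\phi_0$. Since $h\in B$ preserves $\mu$, it is also the equilibrium state of $\phi_0\circ h$. So $\phi_0$ satisfies \eqref{trick} with some H\"older $\psi$, see \cite{Bo}. By the chain rule, so do the logarithms of the full and of the unstable Jacobian of $f$. By Liv\v sic regularity, all three functions are H\"older cohomologous to constants. Hence $f$ preserves a volume, which is $\Ci$ by \cite{LMM}, and both this volume and $\mu$ equal the unique measure of maximal entropy. In particular $\mu$ is $\a$-invariant, and Theorem \ref{main} applies. A rank one factor would give a nontrivial element of $B$ which is not ergodic. This proves (1).

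Assume (1). By \cite[Section 2.5]{RHW}, after passing to a finite index subgroup and to a nilmanifold cover, all nontrivial elements in a generic rational plane are ergodic. We choose such a plane containing a hyperbolic element. A finite index subgroup of it acts by automorphisms, and is exponentially mixing for the Haar measure by Gorodnik and Spatzier \cite{GS}. This proves (2). \qed

\subsection{Proof of Theorem \ref{flows}}
(1) Every invariant tensor field $\sigma$ is $\nabla$-parallel. Indeed, $\sigma$ lies in the zero Lyapunov sub-bundle of the tensor bundle, which $\nabla$ preserves. So the restriction of $\nabla\sigma$ to $E^\la$ is an invariant section of a bundle with the single functional $-\la$, and it vanishes. Along $\o$ the covariant derivative is the Lie derivative, which also vanishes. In particular, the torsion and the curvature are parallel.

Geodesics tangent to $\o$ are orbits. Geodesics tangent to $E^s$ or $E^u$ are complete, since an iterate of $f$ makes the initial vector arbitrarily short. On the holonomy bundle, the standard horizontal fields and the fields of the holonomy algebra span a finite dimensional Lie algebra. We have just seen that it is spanned by complete fields. By Palais' theorem \cite{P} all its elements are complete, so $\nabla$ is complete.

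On the universal cover $\tilde M$, every parallel transport therefore extends to an affine transformation \cite[Chapter VI, Corollary 7.9]{KN}. So the group $G$ of affine transformations of $\tilde M$ is transitive. It contains the deck group $\Gamma$ and the lifts of all $\a(a)$, which normalize $\Gamma$.

\vskip.1cm
(2) Let $\beta(a,x)$ be the logarithm of the Jacobian of $\a(a)$ on $E^\la$. This is a smooth cocycle. For generators $b,b'$ of $B$, the functions $\beta(b,\cdot)$ and $\beta(b',\cdot)$ satisfy \eqref{trick} with $\a(b)$ and $\a(b')$ in place of $f$ and $h$. So $\beta(b,\cdot)$ is measurably cohomologous to a constant. By commutativity and ergodicity of $b$, the same transfer function works for all $a\in A$. Hence the given conformal structure contains a measurable metric $g_\la$ with $\a(a)^*g_\la=e^{2\la(a)}g_\la$. It is an invariant section of a linear extension twisted by a character, so it is $\Ci$ by Theorem \ref{reg}.

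Define $\nabla'$ to be $\nabla$ in the directions of the $E^\la$, and put $\nabla'_Y=\nabla_Y+\la(Y)\Id$ on $E^\la$ for generating fields $Y$. The argument in (1) shows that each $g_\la$ and all invariant tensors are $\nabla'$-parallel. In particular, $g_\la$ is nondegenerate everywhere. Together with a constant metric on the generating fields, the $g_\la$ form a parallel Riemannian metric. So $\nabla'$ is complete, and its torsion and curvature are parallel.

Let $G'$ be the group of isometries of $\tilde M$ which preserve $\nabla'$, the splitting, and the generating fields. As in (1) it is transitive. It has a compact isotropy group $K$ and contains $\Gamma$ as a cocompact lattice. The lifts of $\a(a)$ scale each $g_\la$ by a constant, so they normalize $G'$. Hence they act on $G'/K$ by affine maps. \qed

\end{document}
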